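\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Nm}{Nm}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cR}{\mathcal R}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
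\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\RG}{\mathbf R\Gamma}

\begin{document}

\title[The equivariant main conjecture]
{The Equivariant Main Conjecture via Generic Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the equivariant main conjecture for abelian
number fields and odd $p$, in the form stated by M.~Witte. Neither the
classical main conjecture nor any Euler system bound is assumed. A
deformation at auxiliary primes reduces the required divisibility to
the irreducibility of the generic determinant.
\end{abstract}
\maketitle

\section*{Introduction}

For an abelian number field, the main conjecture of Iwasawa theory
computes characteristic ideals of class groups in the cyclotomic
$\Z_p$-tower, one Dirichlet character at a time. The answer involves
Stickelberger elements for odd characters and cyclotomic units for even
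ones. The first proof, by B.~Mazur and A.~Wiles \cite{MW}, uses modular
curves. A second one rests on V.~A.~Kolyvagin's derivative classes; see
\cite{Ru}, \cite{Gr} and \cite{HK}.

D.~Burns and C.~Greither \cite{BG} (see also \cite{Fl}) refined the
conjecture to a statement over the whole group ring, and M.~Witte
\cite{Wi} proved it in the following generality. Let $p$ be odd,
$K_\infty$ the cyclotomic $\Z_p$-extension of an abelian field, $\cO$
the ring of integers of a finite extension of $\Q_p$, and
$\rho\colon G_\Q\to\cO^\times$ a continuous character. Let
$U\subset\Spec\Z$ be a dense open set all of whose primes have
ramification index prime to $p$ in $K_\infty/\Q$. These data determine
an Iwasawa cohomology complex $R^\bullet$ over
$\Omega=\cO[[\Gal(K_\infty/\Q)]]$, a cyclotomic element
$c\in H^1(R^\bullet)$, and an $L$-element $L$.

\begin{thm}[see Theorem~\ref{thm:main}]
The complex $R^\bullet/\Omega c$ is perfect and torsion. Moreover,
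\begin{enumerate}
\item it is acyclic at each prime of $\Omega$ of codimension $1$ that
contains $p$;
\item its characteristic ideal is $L\Omega$.
\end{enumerate}
\end{thm}

The proofs known to us start from the non-equivariant theory. Burns and
Greither use \cite{MW}. Witte uses \cite{HK}, and through it
Kolyvagin's method and K.~Kato's explicit reciprocity law. The more
recent approach through the module of all Euler systems
(\cite{BBDS}, \cite{SK}) also takes divisibilities of main conjecture
type, or the theory of Kolyvagin systems, as input.

The proof below needs none of this, and no Coleman map. Its arithmetic
inputs are class field theory (including Tate's duality and Euler
characteristic theorems), the theorems of Chebotarev and Stickelberger,
the class number formula with Dirichlet's formulae at $s=0$, and the
theorem of Ferrero and Washington. The last is used once, and is itself
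a consequence of (i). The classical main conjecture comes out as the
case $K_\infty=\Q_\infty$.

Here is the idea. The theorem says that the ratio $u$ of $c$,
respectively $L$, to a generator of the determinant of cohomology is a
unit. At a prime of codimension $1$ not containing $p$, the cohomology
is computed by a matrix $M$ of size $h\times(h+1)$, respectively
$h\times h$. In the first case $c$ lies in the kernel of $M$; in the
second $L$ kills the cokernel. If the entries of $M$ were independent
variables, this alone would make $u$ integral. We make them independent
by allowing ramification at auxiliary primes, one for each entry. Once
$u$ is integral, the class number formula for one extension of degree
$p$ shows that it is a unit.

Several ingredients are due to others. The closest work is that of
R.~Xu \cite{Xu}, which develops arguments that it attributes to OpenAI
and to Y.~Fan and X.~Wan (see \S\S1.5 and 1.7 there). In it, auxiliary
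primes with generic Bockstein matrix are found by means of cochains and
commutators, and yield an Euler system divisibility at the prime above
$p$; the other primes are left to Rubin's theorem.
Section~\ref{sec:primes} is a version of that construction; for similar
cochain formulae see \cite{Mo}. What we add is its use at the primes
\emph{not} containing $p$, where it replaces Kolyvagin's method, the
passage to a completely generic matrix, and the treatment of odd
characters from Stickelberger's annihilation theorem alone (compare
\cite{Bu}, which uses Kolyvagin systems). The limit process is the
patching of \cite{TW}. The use of $\mu=0$ comes from \cite{BG} and
\cite{Wi}, and the local factors are as in \cite{Wi}. Removing trivial
zeros by auxiliary ramification goes back to \cite{Wil}; compare
\cite[Lemma~3.6]{SK}. For concluding with the class number formula at a
finite level, compare \cite{HK}, \cite{JK} and \cite{BBDS}.

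Section~\ref{sec:algebra} contains the algebra we need.
Sections~\ref{sec:cohomology} and~\ref{sec:elements} introduce the
cohomology and the ratio $u$. Its integrality is proved in
Sections~\ref{sec:primes} and~\ref{sec:integrality}, and its
invertibility in Section~\ref{sec:cnf}. The last section deduces the
theorem.

\section{Characteristic Ideals and Generic Matrices}\label{sec:algebra}

Let $R$ be a reduced noetherian ring with total ring of fractions
$Q(R)$. For a perfect complex $C$ put $D(C)=(\det_RC)^{-1}$. This
invertible module commutes with base change and is multiplicative in
distinguished triangles \cite{KM}. If $Q(R)\otimes C$ is acyclic, then
$C$ is called \emph{torsion}, and $D(C)\subset Q(R)$ is its
\emph{characteristic ideal} $\Char C$. If $Q(R)\otimes C$ is a free
module of rank one placed in degree $1$, then
$D(C)\subset Q(R)\otimes H^1(C)$.

Two-term complexes will always sit in degrees $1$ and $2$. Let $M$ be
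an $h\times(h+e)$ matrix with $e\in\{0,1\}$. Write $\delta(M)$ for
$\det M$ if $e=0$, and for the vector of signed maximal minors if
$e=1$; for $h=0$ this means $\delta(M)=1$. If $R$ is a domain and $M$
has rank $h$, then
\begin{equation}\label{eq:minors}
D\bigl([R^{h+e}\xrightarrow{M}R^h]\bigr)=R\,\delta(M).
\end{equation}
If $R$ is finite and flat over $\Z_p$ and $\Char C=aR$, then
\begin{equation}\label{eq:norm}
\Nm_{R/\Z_p}(a)\sim\prod_i|H^i(C)|^{(-1)^i},
\end{equation}
where $\sim$ means equality up to $\Z_p^\times$. This reduces to the
case $R=\Z_p$, because the $\Q_p$-determinant of a $Q(R)$-linear map is
the norm of its $Q(R)$-determinant.

By a \emph{free complex} we mean a bounded complex of free modules of
finite rank. Over a noetherian local ring, a free complex is a direct
sum of shifts of $[R\xrightarrow{1}R]$ and of a \emph{minimal} complex,
whose differentials vanish modulo the maximal ideal. A
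quasi-isomorphism of minimal complexes is an isomorphism.

\begin{lem}\label{lem:lift}
Let $R\to R'$ be a surjection of noetherian local rings and $C$ a
perfect complex over $R$. Every free complex representing
$R'\otimes^{\mathbf L}_RC$ is the reduction of a free complex
representing $C$.
\end{lem}
\begin{proof}
Its minimal summand is the reduction of a minimal complex for $C$. The
other summands obviously lift.
\end{proof}

\begin{lem}\label{lem:generic}
Let $(R,\fm)$ be a regular local ring. Suppose that the entries of the
$h\times(h+e)$ matrix $M$ lie in $\fm$ and are linearly independent in
$\fm/\fm^2$. If $e=0$, the annihilator of the cokernel of $M$ lies in
$R\,\delta(M)$. If $e=1$, the kernel of $M$ is $R\,\delta(M)$.
\end{lem}
\begin{proof}
We may assume $h>0$. The graded ring of $R$ is a polynomial ring, and
the initial forms of the maximal minors are generic determinants. They
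are irreducible and pairwise non-proportional. Hence the minors are
pairwise non-associated prime elements of the factorial ring $R$. If
$e=0$ and $s$ kills the cokernel, then $MN=s\cdot\mathrm{id}$ for some
matrix $N$. So $\det M$ divides $s^h$, and therefore $s$. If $e=1$, a
vector in the kernel is $t\,\delta(M)$ with $t\in Q(R)$. The
denominator of $t$ divides two non-associated primes, so it is a unit.
\end{proof}

\section{Iwasawa Cohomology and Local Factors}\label{sec:cohomology}

Throughout, $p$ is odd and $\cO$ is the ring of integers of a finite
extension $E$ of $\Q_p$, with uniformiser $\pi$ and residue field $\F$.
Let $\Gamma$ be the Galois group of the $\Z_p$-extension
$\Q_\infty/\Q$, put $\Lambda=\cO[[\Gamma]]$, and let
$\kappa\colon G_\Q\to\Gamma$ be the projection. We write $\eps$ for the
cyclotomic character and $G_v$, $I_v$, $\Fr_v$ for a decomposition
group, its inertia subgroup and an arithmetic Frobenius at $v$. The
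letter $S$ denotes a finite set of primes containing $p$, and $G_S$ is
the Galois group of the maximal extension of $\Q$ unramified outside
$S\cup\{\infty\}$.

Let $A$ be a finite product of complete noetherian local rings with
finite residue fields of characteristic $p$. For a continuous character
$\psi\colon G_S\to A^\times$ put
\[
C_S(\psi)=\RG(G_S,A(\eps\psi^{-1})).
\]
This complex is represented by finitely generated projective modules in
degrees $0,1,2$. It commutes with derived change of rings and,
functorially, with derived tensor product by finitely generated
$A$-modules (\cite[Prop.~1.6.5]{FK}, \cite[Prop.~3.4.4]{Ne}). If $A$ is
local, put $e=1$ if $\psi$ is even and $e=0$ if $\psi$ is odd. By
Tate's formula \cite[I.5.1]{Mi}, the alternating sum of the ranks is
$-e$.

\begin{defn}
A \emph{family} is a character $\psi=\psi_0\kappa\colon G_\Q\to
A^\times$, where $A=\Lambda[\Delta]$ for a finite abelian $p$-group
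$\Delta$, and $\psi_0\colon G_\Q\to\cO[\Delta]^\times$ is continuous.
\end{defn}

Such a ring $A$ is local. Its only prime of codimension $1$ containing
$p$ is $\fp=\ker(A\to\F[[\Gamma]])$, and
$A\subset A_\fp=\Lambda_{(\pi)}[\Delta]\subset Q(A)$. Clearly
\begin{equation}\label{eq:transc}
\psi(g)\bmod\fp\ \text{ is transcendental over $\F_p$ if }
\kappa(g)\ne1.
\end{equation}
In particular the Euler factor $\cE_\ell=1-\psi(\Fr_\ell)^{-1}$ is a
unit of $A_\fp$ for $\ell\neq p$.

Let $f\not\equiv2\pmod4$ be a positive integer whose set of prime
divisors is $S\setminus\{p\}$. Put $F_n=\Q(\mu_{fp^n})$ for $n\geq1$,
$\cG=\Gal(F_\infty/\Q)$ and $\A=\Z_p[[\cG]]$, and let
$\Psi\colon G_S\to\A^\times$ be the tautological character. The group
$\cG$ is the product of $\Gamma$ and a finite group, so the components
of $\Psi$ in the local factors of $\A$ are families. By the
Kronecker--Weber theorem, every family unramified outside $S$ arises
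from $\Psi$, for suitable $f$, through a homomorphism $\A\to A$. We
denote this homomorphism by $\psi$ too.

For a number field $F$ write $H^i_F=H^i(\cO_{F,S},\Z_p(1))$. Shapiro's
lemma gives $H^i(C_S(\Psi))=\varprojlim H^i_{F_n}$. Kummer theory and
the computation of the Brauer group \cite[II.2.1]{Mi} give
$H^1_F=\Z_p\otimes\cO_{F,S}^\times$ and an exact sequence
\begin{equation}\label{eq:H2}
0\to\Z_p\otimes\Cl(\cO_{F,S})\to H^2_F\xrightarrow{\inv}
\bigoplus_{w\mid S}\Z_p\xrightarrow{\sum}\Z_p\to0.
\end{equation}

\begin{lem}\label{lem:mu}
For a family $\psi$ unramified outside $S$, the complex
$C_S(\psi)_\fp$ is quasi-isomorphic to a free $A_\fp$-module of rank
$e$ in degree $1$.
\end{lem}
\begin{proof}
By Ferrero and Washington \cite{FW},
$\varprojlim\Z_p\otimes\Cl(F_n)$ is finitely generated over $\Z_p$.
Only finitely many primes of $F_\infty$ lie above $S$, so by
\eqref{eq:H2} the same holds for $H^2(C_S(\Psi))$. This module is thus
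killed by a monic polynomial in a generator of $\Gamma$. By
\eqref{eq:transc}, its base change $H^2(C_S(\psi))$ vanishes at $\fp$.
Also $(A/\fp)(\eps\psi^{-1})$ has no nonzero invariants. So the minimal
complex of $C_S(\psi)_\fp$ is concentrated in degree $1$, and Tate's
formula gives its rank.
\end{proof}

In the next lemma $j$ is the inclusion of the generic point. The
functor $j_*$ is applied to the finite quotients of the coefficients,
and cohomology is continuous \'etale cohomology.

\begin{lem}\label{lem:local}
Let $\psi$ be a family unramified outside $S$, let
$T\subset S\setminus\{p\}$, and let $U$ be the complement of
$S\setminus T$ in $\Spec\Z$. Let $\fa_\ell\subset A$ be the ideal
generated by $\psi(I_\ell)-1$. There is a distinguished triangle
\[
\RG(U,j_*A(\eps\psi^{-1}))\to C_S(\psi)\to
\bigoplus_{\ell\in T}
\bigl[A/\fa_\ell\xrightarrow{\cE_\ell}A/\fa_\ell\bigr].
\]
If $\psi$ is unramified at $T$, the first term is
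$C_{S\setminus T}(\psi)$.
\end{lem}
\begin{proof}
For locally constant $p$-primary coefficients on an open subscheme of
$\Spec\Z[1/p]$, \'etale and Galois cohomology agree \cite[II.2.9]{Mi}.
Let $N$ be a finite quotient of $A(\eps\psi^{-1})$. Its higher direct
images under $U\setminus T\to U$ are supported on $T$, with stalks
$H^q(I_\ell,N)$. These are $N(-1)_{I_\ell}$ for $q=1$ and zero for
$q>1$. Now take cohomology over $\F_\ell$ and pass to the limit.
\end{proof}

\section{Cyclotomic Elements and $L$-Elements}\label{sec:elements}

Embed $\overline\Q$ in $\mathbb C$ and in $\overline\Q_p$, and put
$\zeta_N=\exp(2\pi i/N)$. Let $p_\pm\in\A$ be the projectors attached
to complex conjugation, and let $[a]$ be the automorphism
$\zeta\mapsto\zeta^a$. The elements
\[
\xi_n=\sum_{0<a<fp^n,\ (a,fp)=1}
\Bigl(\frac a{fp^n}-\frac12\Bigr)[a]^{-1}\in\Q[\Gal(F_n/\Q)]
\]
are compatible in $n$. Stickelberger's theorem \cite[\S6.2]{Wa} says
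that for $g\in\cG$ the element $(\eps(g)-g)\xi_n$ has coefficients in
$\Z_p$ and kills $\Z_p\otimes\Cl(F_n)$. Thus the $\xi_n$ define
$\xi\in(\eps(\gamma)-\gamma)^{-1}\A$, where $\gamma$ generates
$\Gamma$.

Let $\psi$ be a family unramified outside $S$. Define
$c_S(\psi)\in H^1(C_S(\psi))$ as the image of
$p_+\cdot(1-\zeta_{fp^n})_n\in H^1(C_S(\Psi))$, and put
$L_S(\psi)=\psi(p_+-p_-\xi)$. The latter lies in $A_\fp$ by
\eqref{eq:transc}. For even $\psi$ we have $L_S(\psi)=1$ and set
$z_S(\psi)=c_S(\psi)$. For odd $\psi$ we have $c_S(\psi)=0$ and set
$z_S(\psi)=L_S(\psi)$. The distribution relations for $1-\zeta_N$ and
for the first Bernoulli polynomial show that $z_S(\psi)$ does not
depend on $f$, and that
\begin{equation}\label{eq:dist}
z_{S\cup\{\ell\}}(\psi)=\cE_\ell\,z_S(\psi)\qquad(\ell\notin S).
\end{equation}

\begin{lem}\label{lem:stick}
Let $\psi$ be odd, $g\in G_\Q$, and $\sigma_v\in G_v$ for $v\in S$.
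Then
\[
(\eps(g)-\psi(g))\,L_S(\psi)\prod_{v\in S}(1-\psi(\sigma_v))
\]
lies in $A$ and kills $H^2(C_S(\psi))$.
\end{lem}
\begin{proof}
In \eqref{eq:H2} for $F_n$, the element $\prod_v(1-\sigma_v)$ kills the
local terms and $(\eps(g)-g)\xi$ kills the class group. Pass to the
limit and apply $\psi$.
\end{proof}

By Lemma~\ref{lem:mu}, $D(C_S(\psi))_\fp$ equals $H^1(C_S(\psi))_\fp$
for even $\psi$ and $A_\fp$ for odd $\psi$. In both cases it contains
$z_S(\psi)$.

\begin{defn}\label{def:u}
Choose an $A$-basis $\delta$ of $D(C_S(\psi))$ and define
$u(\psi)\in A_\fp$ by $z_S(\psi)=u(\psi)\,\delta$.
\end{defn}

\begin{lem}\label{lem:u}
Up to $A^\times$, the element $u(\psi)$ depends only on $\psi$. If
$\varphi\colon A\to A'$ is a continuous homomorphism such that
$\varphi\psi$ is a family, then $\varphi$ extends to
$A_\fp\to A'_{\fp'}$, and $u(\varphi\psi)=\varphi(u(\psi))$ up to
$(A')^\times$.
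\end{lem}
\begin{proof}
Adding a prime $\ell$ to $S$ multiplies both $D(C_S(\psi))$ and
$z_S(\psi)$ by $\cE_\ell$, by Lemma~\ref{lem:local} and
\eqref{eq:dist}. The prime $\varphi^{-1}(\fp')$ contains $p$ and is not
maximal, by \eqref{eq:transc}, so it is $\fp$. Finally, the complex and
the element $z_S$ commute with base change.
\end{proof}

We shall show that $u(\psi)\in A^\times$.

\section{Auxiliary Primes}\label{sec:primes}

Let $\chi\colon G_S\to\cO^\times$ be a continuous character that is
non-trivial on $\ker\eps$ and on $G_v$ for every $v\in S$. Put
\[
\alpha=\eps\chi^{-1},\qquad V^i=H^i(G_S,E(\alpha)),\qquad h=\dim V^2.
\]
Then $V^0=0$ and $\dim V^1=h+e$. Put $r=h(h+e)$.

\begin{prop}\label{prop:primes}
There exist $\tau\in G_S$ with $\eps(\tau)=1\neq\chi(\tau)$, a basis
$\Theta_1,\dots,\Theta_r$ of $\Hom_E(V^1,E^h)$ and, for each $m\geq1$,
distinct primes $\ell_{1,m},\dots,\ell_{r,m}\notin S$ and characters
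$\lambda_{k,m}\colon G_\Q\to\Z/p^m$ of conductor $\ell_{k,m}$, with the
following properties. Write
$S_m=S\cup\{\ell_{1,m},\dots,\ell_{r,m}\}$.
\begin{enumerate}
\item For each $k$, $\Fr_{\ell_{k,m}}\to\tau$ in $G_S^{\mathrm{ab}}$ as
$m\to\infty$.
\item Let $a_1,\dots,a_r\in H^1(G_S,\cO(\alpha))$. Suppose that for
every $n$ there are infinitely many $m\geq n$ such that
$\sum_k\lambda_{k,m}\cup a_k=0$ in $H^2(G_{S_m},\cO(\alpha)/p^n)$. Then
$\sum_k\Theta_k(a_k)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: bilinear forms.} Let $K$ be the field generated over
$\Q(\mu_{p^\infty})$ by the $p$-power roots of the primes in $S$.
Complex conjugation inverts the abelian pro-$p$ group
$\Gal(K/\Q(\mu_{p^\infty}))$, so every character of $\Gal(K/\Q)$ is
trivial on it. Hence $\chi$ does not factor through $\Gal(K/\Q)$.
Choose $\tau$ fixing $K$ with $\chi(\tau)\neq1$.

Let $\mathcal A$ be the $\cO$-span of $h+e$ cocycles
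$G_S\to\cO(\alpha)$ whose classes form a basis of $V^1$. By local
duality, $H^2(G_v,E(\alpha))=0$ for $v\in S$. So Poitou--Tate duality
\cite[I.4.10]{Mi} identifies the dual of $V^2$ with the kernel of
$H^1(G_S,E(\chi))\to\bigoplus_{v\in S}H^1(G_v,E(\chi))$. Let
$\mathcal B$ be the $\cO$-span of $h$ cocycles $G_S\to\cO(\chi)$ whose
classes form a basis of this kernel. After scaling, we may assume that
they are coboundaries with values in $\cO(\chi)$ on each $G_v$,
$v\in S$, and that their values are divisible by $\chi(\tau)-1$.

For $a\in\mathcal A$ and $b\in\mathcal B$, the class of $a\cup b$ in
$H^2(G_S,\cO(1))$ is locally trivial. It vanishes by \eqref{eq:H2} for
$F=\Q$. Choose continuous cochains $\phi_{a,b}$, bilinear in $(a,b)$,
with $d\phi_{a,b}=a\cup b$. Explicitly,
\begin{equation}\label{eq:phi}
\phi_{a,b}(gg')=\phi_{a,b}(g)+\eps(g)\phi_{a,b}(g')-a(g)\chi(g)b(g').
\end{equation}
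For $g\in G_S$ with $\chi(g)\neq1$ define a bilinear form
$\mathcal A\times\mathcal B\to E$ by
\[
\Theta_g(a,b)=\phi_{a,b}(g)+\frac{a(g)\chi(g)b(g)}{\chi(g)-1}.
\]

\emph{Step 2: these forms span.} Let
$N=\ker\eps\cap\ker\chi\subset G_S$. On $N$ the cocycles $a$ and $b$
are homomorphisms, so they vanish at a commutator
$q=gg'g^{-1}g'^{-1}$ with $g,g'\in N$. By \eqref{eq:phi},
$\phi_{a,b}(qg'')=\phi_{a,b}(q)+\phi_{a,b}(g'')$ for all $g''\in G_S$.
Taking $g''=\tau$ and $g''=g'g$, we get
\begin{equation}\label{eq:comm}
(\Theta_{q\tau}-\Theta_\tau)(a,b)=\phi_{a,b}(q)=a(g')b(g)-a(g)b(g').
\end{equation}

The chosen bases $(a^i)$ of $\mathcal A$ and $(b^j)$ of $\mathcal B$
are jointly linearly independent as functions on $N$. Indeed, $\alpha$
and $\chi$ are non-trivial characters of the abelian group $G_S/N$, so
they have no $H^1$ over $E$ on this group, and restriction to $N$ is
injective on cohomology. Moreover, under conjugation the $a^i$
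transform by $\alpha$ and the $b^j$ by $\chi$, and these characters
have opposite parity.

Suppose now that
$\sum c_{ij}\bigl(a^i(g')b^j(g)-a^i(g)b^j(g')\bigr)=0$ for all
$g,g'\in N$. Varying $g$ gives $\sum_jc_{ij}b^j(g')=0$ for each $i$,
and varying $g'$ gives $c_{ij}=0$. Hence the forms \eqref{eq:comm} span
the space of all bilinear forms. We can therefore choose
$g_1,\dots,g_r$ of the form $q\tau$ such that the $\Theta_{g_k}$ are a
basis. Put $\Theta_k(a)=(\Theta_{g_k}(a,b^j))_j$. Each $g_k$ fixes $K$,
since $N$ acts on $K$ through an abelian group.

\emph{Step 3: the primes.} By Chebotarev's theorem we can choose the
primes $\ell_{k,m}$, and places above them, so that
$\Fr_{\ell_{k,m}}\to g_k$ in $G_S$ and $\Fr_{\ell_{k,m}}$ fixes all
$p^m$-th roots of $1$ and of the primes in $S$. This gives (i). For
$\ell=\ell_{k,m}$ we have $\ell\equiv1\pmod{p^m}$, and every $v\in S$
is a $p^m$-th power modulo $\ell$. So there is a surjective character
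$\lambda_{k,m}$ of conductor $\ell$, and it vanishes on $G_v$ for all
$v\in S$. It is totally ramified at $\ell$. By local duality we may
scale it so that
\begin{equation}\label{eq:normalise}
\inv_\ell(\lambda_{k,m}\cup y)=y(\Fr_\ell)
\end{equation}
for all unramified cocycles $y\colon G_\ell\to(\Z/p^m)(\eps)$.

\emph{Step 4: reciprocity.} In (ii) we may scale the $a_k$ and assume
that they are cocycles in $\mathcal A$. Fix $b\in\mathcal B$ and $n$,
and take a large $m$ as in (ii). We drop the index $m$ and compute with
cochains of $G_{S_m}$ modulo $p^n$. Write
$\sum_k\lambda_k\cup a_k=d\nu$. Then
\[
\omega=\nu\cup b+\sum_k\lambda_k\cup\phi_{a_k,b}
\]
is a $2$-cocycle with values in $\cO(1)/p^n$. Its local invariants at
the primes of $S_m$ therefore add up to zero.

For each $v\in S_m$ we have $b|_{G_v}=d\beta_v$ with
$\beta_v\in\cO(\chi)$. For $v\in S$ this was arranged in Step 1. For
the other $v$ take $\beta_v=b(\Fr_v)/(\chi(\Fr_v)-1)$, which is
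integral for large $m$. The cochains
$y_{k,v}=\phi_{a_k,b}+a_k\cup\beta_v$ on $G_v$ are cocycles, and
\[
\omega|_{G_v}+d(\nu\cup\beta_v)=\sum_k\lambda_k\cup y_{k,v}.
\]
For $v\in S$ the right side is zero. For $v=\ell_i$ all $y_{k,v}$ are
unramified, and so are the $\lambda_k$ with $k\neq i$. Only the term
$k=i$ contributes, and \eqref{eq:normalise} gives
$\inv_v\omega=y_{i,v}(\Fr_v)=\Theta_{\Fr_v}(a_i,b)$. Thus
\[
\sum_k\Theta_{\Fr_{\ell_{k,m}}}(a_k,b)\equiv0\pmod{p^n}.
\]
Letting first $m$ and then $n$ tend to infinity proves (ii).
\end{proof}

\section{Integrality}\label{sec:integrality}

Fix a Frobenius element $\sigma_p\in G_p$ with $\eps(\sigma_p)=1$. It
exists because $\Q_p(\mu_{p^\infty})/\Q_p$ is totally ramified.

\begin{lem}\label{lem:key}
Let $\psi$ be a family with $A=\Lambda$ and $\psi(\sigma_p)\neq1$. Then
$u(\psi)\in\Lambda$.
\end{lem}
\begin{proof}
As $u(\psi)\in\Lambda_{(\pi)}$, it has a distinguished polynomial as
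denominator. Enlarge $\cO$ so that this polynomial splits. It then
suffices to show $u(\psi)\in\Lambda_\fq$ when $\fq$ is the kernel of an
$\cO$-algebra map $\Lambda\to\cO$.

Let $S$ consist of $p$ and the primes at which $\psi$ ramifies. For
$v\in S\setminus\{p\}$ choose $\sigma_v\in I_v$ with
$\psi(\sigma_v)\ne1$. For all $v\in S$ we have $\kappa(\sigma_v)=1$, so
$\psi(\sigma_v)\in\cO\setminus\{1\}$. Hence
Proposition~\ref{prop:primes} applies to $\chi=\psi\bmod\fq$, and we
use its notation. Note that $\psi(\tau)=\chi(\tau)$.

\emph{Step 1: deformation.} Put $B=\Lambda[[x_1,\dots,x_r]]$ and
$(x)=(x_1,\dots,x_r)$. Let $J_m$ be the ideal generated by the
$(1+x_k)^{p^m}-1$. Then
\[
\psi_m=\psi\prod_k(1+x_k)^{-\lambda_{k,m}}
\]
is a family with values in $B/J_m=\Lambda[(\Z/p^m)^r]$. Let $P$ be a
free complex in degrees $0,1,2$ representing $C_S(\psi)$. By
Lemma~\ref{lem:local}, $C_{S_m}(\psi)$ is represented by a free complex
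that contains $P$ with quotient
$\bigoplus_k[\Lambda\xrightarrow{\cE_{\ell_{k,m}}}\Lambda]$. By
Lemma~\ref{lem:lift}, this complex is $P_m/(x)$ for a free complex
$P_m$ over $B/J_m$ representing $C_{S_m}(\psi_m)$. The ranks of $P_m$
do not depend on $m$. We use bases lifting a fixed basis of $P$ and the
standard bases of the quotient.

If $\psi$ is even, fix a cocycle $z\in P^1$ representing $c_S(\psi)$.
By \eqref{eq:dist}, after adjusting by a coboundary,
$c_{S_m}(\psi_m)$ is represented by a cocycle $z_m\in P_m^1$ that
reduces to $\prod_k\cE_{\ell_{k,m}}\cdot z$ modulo $(x)$.

If $\psi$ is odd, put $z=L_S(\psi)$, put $\sigma_v=\Fr_v$ for
$v\in S_m\setminus S$, and let
\[
z_m=(1-\psi_m(\sigma_p))\,L_{S_m}(\psi_m)
\prod_{v\in S_m}(1-\psi_m(\sigma_v)).
\]
By Lemma~\ref{lem:stick}, $z_m\in B/J_m$ and there is a map
$N_m\colon P_m^2\to P_m^1$ with $dN_m=z_m\cdot\mathrm{id}$.

In both cases $z_m\equiv t_mz\pmod{(x)}$, where $t_m\in\Lambda$ is a
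product of factors $1-\psi(\sigma_v)$ with $v\in S$ and
$1-\psi(\Fr_{\ell_{k,m}})^{\pm1}$. By
Proposition~\ref{prop:primes}(i), $t_m$ tends to a nonzero constant
$t\in\cO$.

\emph{Step 2: the limit.} Lift to $B$ the entries of the differentials
of $P_m$, of $z_m$ and of $N_m$. Since $B$ is compact, they converge
along a subsequence. Since $J_m\to0$, the limits form a free complex
$\tilde P$ over $B$ and an element $\tilde z\equiv tz\pmod{(x)}$. In
the even case $\tilde z$ is a $1$-cocycle, and in the odd case it is a
scalar killing $H^2(\tilde P)$. The complex $\tilde P/(x)$ contains $P$
with quotient $[\Lambda^r\xrightarrow{1-\chi(\tau)^{-1}}\Lambda^r]$.
Hence $P\to\tilde P/(x)$ is a quasi-isomorphism after inverting $p$.

Let $R$ be the localisation of $B$ at the prime $(\fq,x)$. It is a
regular local ring with residue field $E$, and $R/(x)=\Lambda_\fq$. The
fibre $E\otimes\tilde P$ has cohomology $V^i$. So the minimal summand
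of $R\otimes\tilde P$ has the form $[R^{h+e}\xrightarrow{M}R^h]$, and
modulo $(x)$ it represents $C_S(\psi)_\fq$.

\emph{Step 3: $M$ is generic.} Modulo $I=(\fq,(x)^2)$ we can write
$M\equiv\sum_kx_kY_k$ with $Y_k\in\Hom_E(V^1,V^2)$. The $Y_k$ are
obtained by inverting $p$ from the connecting map of the complex
$\tilde P$ tensored with
\[
0\to\bigoplus_k\cO x_k\to B/I\to\cO\to0.
\]
Suppose that $\sum_kY_k(a_k)=0$ with $a_k\in V^1$. After scaling, the
$a_k$ come from $H^1(P/\fq)=H^1(G_S,\cO(\alpha))$, and the relation
holds already in $H^2(\tilde P/(\fq,x))$.

Fix $n$. For large $m$ in our subsequence, $\tilde P$ and $P_m$ agree
modulo the open ideal $(I,p^n)$. Modulo this ideal, $P_m$ computes the
cohomology of $G_{S_m}$ acting through
$\alpha\cdot(1+\sum_k\lambda_{k,m}x_k)$. For this action the coboundary
of the constant lift of a cocycle $a$ is
$\sum_kx_k\,\lambda_{k,m}\cup a$. Our relation thus gives
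$\sum_k\lambda_{k,m}\cup a_k=0$ in $H^2(G_{S_m},\cO(\alpha)/p^n)$. By
Proposition~\ref{prop:primes}(ii), $\sum_k\Theta_k(a_k)=0$.

So the kernel of $(Y_k)\colon(V^1)^r\to V^2$ lies in that of the
surjection $(\Theta_k)\colon(V^1)^r\to E^h$. As $\dim V^2=h$, the two
maps differ by an isomorphism $V^2\cong E^h$. Therefore the $Y_k$ form
a basis of $\Hom_E(V^1,V^2)$. This means that the $r$ entries of $M$
reduce modulo $I$ to independent linear forms in $x_1,\dots,x_r$.

Lemma~\ref{lem:generic} now gives $\tilde z\in R\,\delta(M)$, where in
the even case we project $\tilde z$ to the minimal summand. Reducing
modulo $(x)$ and using \eqref{eq:minors}, we get
$t\,z_S(\psi)\in D(C_S(\psi))_\fq$. Since $t$ is a unit of
$\Lambda_\fq$, this proves $u(\psi)\in\Lambda_\fq$.
\end{proof}

\begin{prop}\label{prop:integral}
For every family $\psi$ we have $u(\psi)\in A$.
\end{prop}
\begin{proof}
First let $A=\Lambda$. By Lemma~\ref{lem:key} we may assume
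$\psi(\sigma_p)=1$. Fix $m\geq1$. Since $p$ is not a $p$-th power in
$\Q(\mu_{p^m})$, there is a prime $\ell\equiv1\pmod{p^m}$ modulo which
$p$ is not a $p$-th power. Let $\lambda$ be a character of conductor
$\ell$ onto a cyclic group $\Delta$ of order $p^m$. Then
$\lambda(\sigma_p)$ generates $\Delta$. Write
$u(\psi\lambda)=\sum_{g\in\Delta}u_gg$ with $u_g\in\Lambda_{(\pi)}$. By
Lemma~\ref{lem:u} we may normalise it to have augmentation $u(\psi)$.
Summing over the characters $\theta$ of $\Delta$ gives
\[
p^mu_1-u(\psi)=\sum_{\theta\neq1}\theta(u(\psi\lambda)).
\]
By Lemmas~\ref{lem:u} and~\ref{lem:key}, each term on the right is
integral over $\Lambda$, so the left side lies in $\Lambda$. Write
$u(\psi)=a/b$ with $a,b\in\Lambda$ and $\pi\nmid b$. Then
$a\in b\Lambda+(p^m\Lambda_{(\pi)}\cap\Lambda)=b\Lambda+p^m\Lambda$ for
every $m$. Krull's intersection theorem gives $a\in b\Lambda$.

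Now let $A=\Lambda[\Delta]$ be arbitrary and write
$u(\psi)=\sum u_gg$. By the first part, $\theta(u(\psi))$ is integral
over $\Lambda$ for every character $\theta$ of $\Delta$. Fourier
inversion gives $u_g\in\Lambda[1/p]\cap\Lambda_{(\pi)}=\Lambda$.
\end{proof}

\section{The Class Number Formula}\label{sec:cnf}

Decomposition groups of primes in $S$ are open in $\cG$. Choose $n$ so
large that no prime above $S$ splits in $F_{n+1}/F_n$, and put
\[
F=F_n,\quad F'=F_{n+1},\quad G=\Gal(F'/\Q),\quad Z=\Gal(F'/F).
\]
Write $N_Z=\sum_{g\in Z}g$ and $\zeta=\zeta_{fp^{n+1}}$. Let $s$ be the
number of primes of $F$ above $S$. Let $\cU\subset\cU'$ be the groups
of $S$-units of $F$ and $F'$. We write $h_F$, $\Reg_F$ and $w_F$ for
the $S$-class number, the $S$-regulator and the number of roots of
unity.

Let $X$ be the set of characters of $G$ that are non-trivial on $Z$.
They are non-trivial on the decomposition group of each prime in $S$.
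So for $\chi\in X$ the Dirichlet $L$-function of $\chi^{-1}$, with the
Euler factors at $S$ removed, vanishes at $0$ to order exactly $0$ if
$\chi$ is odd and $1$ if $\chi$ is even. Its leading coefficient
$l_\chi$ is
\[
-\chi(\xi_{n+1}),\qquad\text{respectively}\qquad
-\frac12\sum_{g\in G}\chi(g)^{-1}\log|1-g\zeta|.
\]
Let $l^+$ and $l^-$ be the products of the $|l_\chi|$ over the even and
the odd $\chi\in X$. The class number formula for $S$-integers, applied
to $F'$ and $F$, reads
\begin{equation}\label{eq:cnf}
l^+l^-=\frac{h_{F'}\Reg_{F'}/w_{F'}}{h_F\Reg_F/w_F}.
\end{equation}
For these classical formulae see \cite[Ch.~I, \S\S2--3 and Ch.~III,
\S5]{Ta} and \cite[Ch.~4]{Wa}.

Let $G^+$ be the quotient of $G$ by complex conjugation. Let
$\Xi\subset\cU'$ be generated by $\cU$ and the conjugates of
$y=(1-\zeta)(1-\zeta^{-1})$.

\begin{lem}\label{lem:index}
The module $\Xi/\cU$ is free over $\Z[G^+]/(N_Z)$ with basis $y$. The
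index of $\Xi$ in $\cU'$ is finite, and
$[\cU':\Xi]\,l^-\sim p^{s-1}h_{F'}/h_F$.
\end{lem}
\begin{proof}
Let $Y$ and $Y'$ be the free abelian groups on the places of $F$ and
$F'$ above $S\cup\{\infty\}$, with degree zero subgroups $Y_0$ and
$Y_0'$. Put $\Log a=\sum_w\log\|a\|_w\,w$. The two regulators are the
covolumes of $\Log\cU$ and $\Log\cU'$ relative to $Y_0$ and $Y'_0$.

The inclusion $\cU\subset\cU'$ corresponds to the map
$i\colon Y\to(Y')^Z$ that sends $v$ to $N_Zw$ for any $w\mid v$. The
group $Z$ fixes the $s$ finite places and permutes the infinite ones
freely. Hence $iY$ has index $p^s$ in $(Y')^Z$, and the degree map
sends these two groups onto $p\Z$ and $\Z$. It follows that
\[
[(Y_0')^Z:iY_0]=p^{s-1},\qquad
Y'_0/(Y_0')^Z=Y'/(Y')^Z=\Z[G^+]/(N_Z).
\]
In the real span of the last group, $\Log\cU$ maps to zero and $\Log y$
has $\chi$-component $-4l_\chi\neq0$ for each even $\chi\in X$. As $y$
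is real and its norm lies in $\cU$, this proves the first assertion. It
also shows that $\Xi$ has the same torsion as $\cU$, and that
$\Log\Xi$ is a lattice of covolume $p^{s-1}\Reg_F\cdot2^{|X|}l^+$. So
\[
[\cU':\Xi]=\frac{w_{F'}}{w_F}\cdot
\frac{p^{s-1}\Reg_F\,2^{|X|}l^+}{\Reg_{F'}},
\]
and \eqref{eq:cnf} gives the result.
\end{proof}

\begin{prop}\label{prop:unit}
For every family $\psi$ we have $u(\psi)\in A^\times$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:u} it suffices to treat the components of $\Psi$. By
Proposition~\ref{prop:integral} their ratios form an element $u\in\A$.
Put $\cR=\Z_p[G]/(N_Z)$. The kernel of $\A\to\cR$ lies in every maximal
ideal of $\A$, so it is enough to show $\Nm_{\cR/\Z_p}(u)\sim1$.

Let $W=\cR\otimes^{\mathbf L}_\A C_S(\Psi)$. The sequence
$0\to\Z_p[G/Z]\xrightarrow{N_Z}\Z_p[G]\to\cR\to0$ gives $H^0(W)=0$ and
an exact sequence
\[
0\to\Z_p\otimes\cU'/\cU\to H^1(W)\to H^2_F
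\xrightarrow{\mathrm{res}}H^2_{F'}\to H^2(W)\to0.
\]
Restriction multiplies each of the $s$ local invariants by $p$. By
\eqref{eq:H2} its kernel and cokernel are finite, and
\[
|\mathrm{coker}(\mathrm{res})|/|\ker(\mathrm{res})|
\sim p^{s-1}h_{F'}/h_F.
\]
The cyclotomic element maps to $\frac12\otimes y\in H^1(W)$. Let
$\overline W$ be the cone of the resulting map $p_+\cR[-1]\to W$. By
Lemma~\ref{lem:index}, its cohomology is finite and concentrated in
degrees $1$ and $2$, and
\begin{equation}\label{eq:euler}
\frac{|H^2(\overline W)|}{|H^1(\overline W)|}
\sim\frac{p^{s-1}h_{F'}/h_F}{[\cU':\Xi]}\sim l^-.
\end{equation}

Let $\fq\subset\A$ be the kernel of some $\chi\in X$. Since $W[1/p]$
has cohomology only in degree $1$, the complex $C_S(\Psi)_\fq$ is a
free module in degree $1$ over the discrete valuation ring $\A_\fq$.
The identity $z_S=u\delta$ of Definition~\ref{def:u} therefore holds
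over $\A_\fq$ and can be reduced modulo $\fq$. Doing this for all
$\chi\in X$ gives
\[
u\cdot\Char\overline W=(p_+-p_-\xi_{n+1})\cR.
\]
Take norms and use \eqref{eq:norm} and \eqref{eq:euler}. We obtain
$\Nm_{\cR/\Z_p}(u)\,l^-\sim l^-$, as required.
\end{proof}

\section{The Main Theorem}\label{sec:main}

Let $(K_\infty,\rho,U)$ and $\Omega$ be as in the introduction. Note
that $p\notin U$. We recall the definitions of
\cite[\S\S3, 6 and 7]{Wi} in our notation. Define
$\psi\colon G_\Q\to\Omega^\times$ by
$\psi(g)=\eps(g)\rho(g)^{-1}\bar g$, where $\bar g$ is the image of $g$
in $\Gal(K_\infty/\Q)$. The Iwasawa complex is
\[
R^\bullet=\RG_{\mathrm{Iw}}(U_{K_\infty},\cO(\rho))
=\RG(U,j_*\Omega(\eps\psi^{-1})).
\]
Enlarging $\cO$ is faithfully flat and does not affect the assertions
below. So we may assume that $\Omega$ is a product of rings
$A=\Lambda[\Delta]$, indexed by the characters of the prime-to-$p$ part
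of $\Gal(K_\infty/\Q)$.

Fix a factor $A$ and write $\psi$ and $R^\bullet$ also for the
components in it. Then $\psi$ is a family. Let $T$ be the set of primes
of $U$ at which it ramifies, and let $S$ be the union of $T$ and the
complement of $U$. The hypothesis on $U$ gives
$\psi(I_\ell)\subset\cO^\times$ for $\ell\in T$, so $\fa_\ell$ is
generated by a nonzero element of $\cO$. Hence $A/\fa_\ell$ is a
perfect torsion module that embeds in its localisation at $\fp$, where
$\cE_\ell$ is invertible. By Lemma~\ref{lem:local}, the cone of
\begin{equation}\label{eq:compare}
R^\bullet\to C_S(\psi)
\end{equation}
is therefore perfect, is acyclic at $\fp$, and has cohomology only in
degree $2$. Its characteristic ideal is $A$, because its two terms are
equal.

In particular $H^0(R^\bullet)=H^0(C_S(\psi))=0$ and
$H^1(R^\bullet)=H^1(C_S(\psi))$. The elements
$c=c(U_{K_\infty},\rho)$ and $L=L(U_{K_\infty},\rho^{-1}\eps)$ are by
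definition those with components $c_S(\psi)$ and $L_S(\psi)$. Finally,
$R^\bullet/\Omega c$ is the cone of $\Omega c[-1]\to R^\bullet$.

\begin{thm}[{\cite[Theorem~7.4]{Wi}}]\label{thm:main}
For every triple $(K_\infty,\rho,U)$ as above, $R^\bullet/\Omega c$ is
a perfect torsion complex of $\Omega$-modules, and
\begin{enumerate}
\item $(R^\bullet/\Omega c)_\fp$ is acyclic for each prime $\fp$ of
$\Omega$ of codimension $1$ containing $p$;
\item $\Char(R^\bullet/\Omega c)=L\Omega$.
\end{enumerate}
\end{thm}
\begin{proof}
We work in one factor $A$. By the properties of the cone of
\eqref{eq:compare}, we may replace $R^\bullet$ by $C=C_S(\psi)$. By
Proposition~\ref{prop:unit}, $z_S(\psi)$ is a basis of $D(C)$.

If $\psi$ is odd, then $c=0$, the complex $C_\fp$ is acyclic by
Lemma~\ref{lem:mu}, and $\Char C=D(C)=LA$.

If $\psi$ is even, then $c$ is a basis of $D(C)_\fp=H^1(C)_\fp$. So
$Ac$ is free of rank one and $C/Ac$ is perfect. By Lemma~\ref{lem:mu}
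it is acyclic at $\fp$, and hence torsion. Since $D(C)=Ac$ and $L=1$,
we have $\Char(C/Ac)=A=LA$.
\end{proof}

\end{document}
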